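\documentclass[11pt,a4paper]{article}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}

\begin{document}

\title{Ergodicity of infinite lattices of weakly coupled standard maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We place a standard map with parameter $k$ at each site of $\mathbb Z^d$ and couple the momenta of nearest neighbours with strength $\epsilon\in(0,1]$. We prove that the resulting Hamiltonian system is ergodic as soon as $k\epsilon^2$ exceeds an absolute constant. The coupling may thus be arbitrarily weak, and no large value of $k$ is excluded. The system is a K-automorphism, and all local square-integrable observables mix exponentially. Each momentum is approximated by a Brownian motion whose variance is close to Chirikov's value $k^2/2$. In the chain, product states far from equilibrium converge exponentially to Lebesgue measure. Infinite volume is essential: on a set of these parameters of positive measure, every finite chain has a positive measure of KAM tori and is not ergodic. The proof is a contraction estimate in a Hilbert norm that weights each Fourier mode by its frequency at the outermost site.
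\end{abstract}

\section{Introduction}\label{sec:intro}

Let $f_k(q,p)=(q+p+k\sin2\pi q,\ p+k\sin2\pi q)$ be the standard map of $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. On the space $X=(\mathbb T^2)^{\mathbb Z^d}$, $d\ge1$, define $F=F_{k,\epsilon}\colon(q,p)\mapsto(q',p')$ by
\begin{equation}\label{eq:model}
p'_x=p_x+k\sin2\pi q_x,\qquad q'_x=q_x+p'_x+\epsilon\sum_{y\sim x}\sin2\pi(p'_x-p'_y),
\end{equation}
where $y\sim x$ means that $x$ and $y$ are nearest neighbours. This is the period map of the lattice of kicked rotors with Hamiltonian
\[
\sum_x\frac{p_x^2}2-\frac\epsilon{2\pi}\sum_{\{x,y\}:\,x\sim y}\cos2\pi(p_x-p_y)+\frac k{2\pi}\sum_x\cos2\pi q_x\sum_{n\in\mathbb Z}\delta(t-n).
\]
It preserves the product Lebesgue measure $\mu$, and for $\epsilon=0$ it is a product of copies of $f_k$.

Theorem~\ref{thm:main} gives absolute constants $C_{\rm mix}$ and $c_{\rm mix}>0$ such that $(X,\mu,F)$ is a K-automorphism whenever
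\begin{equation}\label{eq:range}
0<\epsilon\le1,\qquad k\epsilon^2\ge C_{\rm mix}.
\end{equation}
In particular it is ergodic and mixing of all orders. If $\phi,\psi\in L^2(\mu)$ depend only on the sites in $[-R,R]^d$, then for $t\ge0$
\begin{equation}\label{eq:mixing}
\Bigl|\int\phi\circ F^t\cdot\psi\,d\mu-\int\phi\,d\mu\int\psi\,d\mu\Bigr|\le2(k\epsilon^2)^{(R+1)/2}\exp(-c_{\rm mix}\epsilon^2t)\,\|\phi\|_2\|\psi\|_2 .
\end{equation}
Each momentum, lifted to $\mathbb R$, satisfies an almost sure invariance principle with variance
\[
\sigma^2=\frac{k^2}2\Bigl(1+O\bigl((k\epsilon^2)^{-1/2}\bigr)\Bigr)
\]
per unit time (Theorem~\ref{thm:diffusion}). For $d=1$ we also prove approach to equilibrium from product states, which are singular with respect to $\mu$ (Theorem~\ref{thm:equilibrium}). Finite chains behave differently. For almost every $(k,\epsilon)$ in an open part of the range \eqref{eq:range}, the chain of $N$ sites is non-ergodic for every $N$, and its momenta grow linearly on a set of positive measure (Theorem~\ref{thm:finite}). So \eqref{eq:model} is an explicit analytic system with nearest-neighbour interaction for which the ergodic hypothesis fails at every finite length and holds in the thermodynamic limit.

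Chirikov's picture of the standard map at large $k$ treats successive positions as independent \cite{Chirikov}. It predicts an entropy close to $\log k$, rapid decay of correlations, and diffusion of the momentum at the rate $k^2/2$. The first prediction is now a theorem. OpenAI \cite{OpenAI} proved that the metric entropy is positive for all large $k$. Slijep\v cevi\'c \cite{Slijepcevic} proved that it equals $\log k+O(1)$ and that the orbits with zero exponent fill an area $O(1/\log k)$. The other two predictions are false for area as it stands, because elliptic islands occur for a residual set of large $k$ \cite{Duarte}, and the accelerator islands carry the momentum away at constant speed \cite{Chirikov}. Physicists have long expected these obstacles to disappear when many maps are coupled, and there is extensive numerical support for this \cite{KanekoKonishi,FMV,AltmannKantz}. It is an instance of a basic belief of statistical mechanics, that ergodicity is restored for many degrees of freedom in spite of KAM theory.

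The rigorous results known to us concern systems in which islands have been removed by design. For the standard map this is done by random forcing \cite{BXY,LiuShi} or by an Anosov driver \cite{BergerCarrasco}. The theory of coupled map lattices starts from expanding or uniformly hyperbolic maps \cite{BunimovichSinai,PesinSinai,BricmontKupiainen}. Kapustin \cite{Kapustin} proves thermalization for lattice dynamics given by linear automorphisms. In dual-unitary circuits and their classical versions \cite{BKP,CDKP,Lakshminarayan}, an exact symmetry between space and time makes correlations vanish inside the light cone. The map \eqref{eq:model} has none of these properties. It differs from a product of standard maps by a shear of size $\epsilon$, and for suitable $k$ it has elliptic fixed points.

Our proof does not use the estimates of \cite{OpenAI,Slijepcevic}, but it borrows several ideas. The evolution of Fourier modes through Bessel coefficients goes back to \cite{RRW}. Following the end of the support of an observable is standard in the study of operator spreading \cite{NVH}. Weights that decrease on outgoing frequencies and increase on incoming ones define the anisotropic spaces of hyperbolic dynamics \cite{BKL,BaladiTsujii,FRS}. Here such a weight is attached to the end of the support only. A contraction estimate based on unitarity (Lemma~\ref{lem:unitary}) then makes it work at weak coupling.

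We do not prove that a single standard map is ergodic for any $k$. The lattice with $\epsilon$ much smaller than $k^{-1/2}$ also remains open. So does weak coupling through the positions at every kick, the form used in most numerical work, because there the kick does not amplify the outermost frequency.

\subsection{Structure of the argument}\label{subsec:argument}

Put $K=2\pi k$ and $\kappa=2\pi\epsilon$. The map $F$ is a kick followed by a drift, and its Koopman operator factors as $U=U_{\rm k}U_{\rm d}$. A Fourier mode on $X$ has finitely many nonzero frequencies, $m_x$ for the positions and $l_x$ for the momenta. We call the outermost site of their support the \textbf{edge} of the mode.

Suppose that the edge carries only a momentum frequency $l$. The kick creates there a position frequency $m$ of size about $Kl$. The drift then creates a momentum frequency of size about $\kappa m$ at the next site, which becomes the edge. In both steps the new frequency belongs to a variable on which the function did not depend before. That variable is uniformly distributed, so the squared $L^2$ mass is divided among the new frequencies exactly according to the laws $J_n(Kl)^2$ and $J_n(\kappa m)^2$, whatever happens at the inner sites. The critical set, where the expansion fails, enters only through the small mass that these laws give to small $n$. In the chain this step needs a new site at every iterate, and this is where infinite volume is used.

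Since $U$ is unitary, there are also modes whose edge moves inwards while its frequency decreases. We choose a weight $W$, depending only on the edge, such that both motions decrease $\|W^{-1}f\|$. For a smaller weight $\widetilde W$ we prove
\begin{equation}\label{eq:scheme}
\|WU_{\rm d}W\|\le1,\qquad\|\widetilde W^{-1}U_{\rm k}\widetilde W^{-1}\|\le1,\qquad(\widetilde W/W)^2\le1-c_{\rm mix}\epsilon^2 .
\end{equation}
Together these give $\|W^{-1}UW\|\le1-c_{\rm mix}\epsilon^2$ on functions of mean zero.

The difficulty at weak coupling lies in the modes with $\kappa|m|\ll1$. The drift passes only a fraction of order $(\kappa m)^2$ of their mass to the next site, and an island can keep the kick from increasing $m$. For these modes the gain is of order $\epsilon^2$, and estimating each transition separately would lose more than that in the range \eqref{eq:range}. We use instead the conservation of total mass. It reduces each operator bound in \eqref{eq:scheme} to the positivity of a quadratic form in two variables. The condition on $k\epsilon^2$ comes from the sum $\sum_{m\ne0}J_m(K)^2(\kappa m)^{-2}$.

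\subsection{Structure of the paper}\label{subsec:paper}

Section~\ref{sec:setting} defines edges and weights and proves two tools. Section~\ref{sec:steps} proves the operator bounds in \eqref{eq:scheme}. Section~\ref{sec:main} derives mixing, the K-property and the approach to equilibrium. Section~\ref{sec:diffusion} treats the diffusion of the momenta. Section~\ref{sec:finite}, on finite chains, can be read independently. Appendix~\ref{sec:constants} lists the constants.

\section{Frequencies, edges and weights}\label{sec:setting}

\begin{convention}\label{conv:parameters}
Throughout, $0<\epsilon\le1$ and
\[
K=2\pi k,\qquad\kappa=2\pi\epsilon,\qquad\Lambda=k\epsilon^2 .
\]
Except in Section~\ref{sec:finite} we assume $\Lambda\ge1$. For a site $x$, $|x|$ is its maximum norm. The space $L^2_R$ consists of the functions in $L^2(\mu)$ that depend only on the sites with $|x|\le R$. A function is \textbf{local} if it lies in some $L^2_R$. Norms without a subscript are $L^2$ norms or the corresponding operator norms. The letter $C$ denotes absolute constants, which may change between occurrences.
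\end{convention}

Write $F=F_{\rm d}\circ F_{\rm k}$, where the \textbf{kick} $F_{\rm k}$ is the first equation of \eqref{eq:model} and the \textbf{drift} $F_{\rm d}$ is the second. Each translates one set of variables by a function of the other, so each is invertible and preserves $\mu$. Let $U_{\rm k}f=f\circ F_{\rm k}$, $U_{\rm d}f=f\circ F_{\rm d}$ and $Uf=f\circ F=U_{\rm k}U_{\rm d}f$. The operators $U_{\rm k}^{\pm1}$ preserve $L^2_R$, and $U_{\rm d}^{\pm1}$ map it into $L^2_{R+1}$.

For finitely supported $m,l\colon\mathbb Z^d\to\mathbb Z$, the \textbf{modes} $e_{m,l}=\exp2\pi i(m\cdot q+l\cdot p)$ form an orthonormal basis of $L^2(\mu)$. We have
\begin{align}
U_{\rm k}e_{m,l}&=e_{m,l}\prod_x\exp\bigl(iKl_x\sin2\pi q_x\bigr),\label{eq:kick}\\
U_{\rm d}e_{m,l}&=e_{m,l+m}\prod_x\prod_{y\sim x}\exp\bigl(i\kappa m_x\sin2\pi(p_x-p_y)\bigr).\label{eq:drift}
\end{align}
Thus the kick preserves $l$ and the drift preserves $m$.

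\begin{definition}\label{def:order}
Enumerate the unit vectors of $\mathbb Z^d$ as $v_1,\dots,v_{2d}$, and let $\iota(x)$ be the largest $j$ with $x\cdot v_j=|x|$. Order the sites first by $|x|$, then by $\iota(x)$, and then lexicographically. We write $\prec$ for this order and put $x^+=x+v_{\iota(x)}$.
\end{definition}

The origin is the first site, and each cube $\{|x|\le R\}$ is an initial segment. For $d=1$ one may think of the order $0,-1,1,-2,2,\dots$, with $x^+$ the outer neighbour of $x$.

\begin{lemma}\label{lem:order}
We have $|x^+|=|x|+1$, and $x$ is the only neighbour of $x^+$ among the sites $\preceq x$. Every neighbour $y$ of a site $x'\preceq x$ satisfies $y\preceq x^+$.
\end{lemma}

\begin{proof}
Exactly one coordinate of $x^+$ has modulus $|x|+1$, and a neighbour of norm at most $|x|$ must differ from $x^+$ in that coordinate. This proves the first sentence.

For the second we may assume $|y|=|x|+1$. Then $|x'|=|x|$, and $y=x'+v_j$ with $x'\cdot v_j=|x|$. Hence $\iota(y)=j\le\iota(x')\le\iota(x)=\iota(x^+)$. If equality holds throughout, then $x'$ equals $x$ or precedes it lexicographically, and adding $v_j$ preserves this relation.
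\end{proof}

\begin{definition}\label{def:edge}
The \textbf{edge} of a nonconstant mode $e_{m,l}$ is the last site $x$ with $(m_x,l_x)\ne(0,0)$. It is a \textbf{position edge} if $m_x\ne0$ and a \textbf{momentum edge} otherwise.
\end{definition}

\begin{definition}\label{def:weights}
Let $B\ge1$, and let $c_{\rm wt}\in(0,1)$ be the absolute constant fixed in \eqref{eq:cwt}. For a site $x$ and a nonzero integer $n$ put
\[
\gamma_x(n)=c_{\rm wt}\min\bigl\{(\kappa n)^2,\ |\kappa n|^{1/2},\ \Lambda^{(|x|+1)/2}\bigr\},\qquad
\alpha_x(n)=1+\min\bigl\{|n|,\Lambda^{|x|}\bigr\}^{1/2}.
\]
The \textbf{weights} $W$, $\widetilde W$ and $\Gamma$ are positive operators that are diagonal in the modes. They equal $1$ on constants. On a mode with edge $x$ we set $\Gamma=B^{|x|}$ and
\[
\begin{array}{lll}
W^2=1+\gamma_x(m_x),\quad&\widetilde W^2=1+\frac12\gamma_x(m_x)\quad&\text{at a position edge},\\[1ex]
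W^{-2}=B^2\alpha_x(l_x),&\widetilde W^{-2}=4B^2\alpha_x(l_x)&\text{at a momentum edge}.
\end{array}
\]
We put $G=\widetilde WW^{-1}$.
\end{definition}

The parameter $B$ is needed only for Theorem~\ref{thm:equilibrium}; the other theorems use $B=1$. Because of the truncation at powers of $\Lambda$, all weights and their inverses are bounded on each $L^2_R$. For $B=1$,
\begin{equation}\label{eq:MR}
W^{\pm2}\le M_R:=2\Lambda^{(R+1)/2}\qquad\text{on }L^2_R .
\end{equation}
The operator $1-G^2$ equals $\gamma_x/(2+2\gamma_x)$ at a position edge and $3/4$ at a momentum edge. Since $\gamma_x\ge c_{\rm wt}\epsilon^2$, on functions of mean zero we have
\begin{equation}\label{eq:gap}
G^2\le1-c_{\rm mix}\epsilon^2,\qquad c_{\rm mix}=c_{\rm wt}/4 .
\end{equation}

\subsection{Two tools}\label{subsec:tools}

The Bessel coefficients are defined by $\exp(ia\sin u)=\sum_nJ_n(a)\exp(inu)$. They are real, $\sum_nJ_n(a)^2=1$, and $J_n(a)^2$ is even in $a$ and in $n$.

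\begin{lemma}\label{lem:bessel}
There are absolute constants $0<c_{\rm Bes}\le1\le C_{\rm Bes}$ such that, for all $a>0$:
\begin{enumerate}
\item[(i)] $1-|J_0(a)|\ge c_{\rm Bes}\min(a^2,1)$;
\item[(ii)] $|J_n(a)|\le C_{\rm Bes}a^{-1/2}$ for $|n|\le a/2+2$;
\item[(iii)] for $s\in\{0,1,-1\}$,
\[
\sum_{n\ne0}\frac{J_{n-s}(a)^2}{|n|^{1/2}}\le\frac{C_{\rm Bes}}{a^{1/2}},\qquad\sum_{n\ne0}\frac{J_{n-s}(a)^2}{n^2}\le\frac{C_{\rm Bes}}a .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (ii) we may assume $a\ge16$, so that $|n|\le5a/8$. Consider the phase $a\sin u-nu$. Where $|\sin u|\le1/2$, its first derivative has modulus at least $a/5$. Elsewhere its second derivative has modulus at least $a/2$. Van der Corput's lemma \cite[Chapter VIII]{Stein}, applied on a bounded number of intervals, gives (ii).

For (iii), use (ii) on the terms with $|n|\le a/2$. On the remaining terms use $|n|^{-1/2}\le(2/a)^{1/2}$, $n^{-2}\le2/a$ and $\sum_nJ_n(a)^2=1$.

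Finally, $J_0(a)=1-a^2/4+O(a^4)$ near zero, and $J_0(a)\to0$ at infinity. For $a>0$ we have $|J_0(a)|<1$, because it is the mean of a nonconstant function of modulus one. Compactness gives (i).
\end{proof}

We now fix
\begin{equation}\label{eq:cwt}
c_{\rm wt}=\frac{c_{\rm Bes}}{192\,C_{\rm Bes}} .
\end{equation}

The second tool concerns a weight that amplifies the zero frequency and damps all others. It gives two conditions under which a unitary multiplication operator, weighted on both sides, is still a contraction.

\begin{lemma}\label{lem:unitary}
Let $\Psi$ be a function of modulus one on a finite-dimensional torus, with Fourier coefficients $c_n$. Let $w$ be a Fourier multiplier with $w_0=A\ge1$ and $0<w_n=w_{-n}<1$ for $n\ne0$. Put
\[
j=|c_0|,\qquad S=\sum_{n\ne0}\frac{|c_n|^2}{w_n^{-2}-1}.
\]
Then $\|w\Psi w\|\le1$ in each of the following cases:
\begin{enumerate}
\item[(a)] $w_n^2\le1/2$ for all $n\ne0$, and $A^2\le1+(1-j)/4$;
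\item[(b)] $\max(j,S)\le1/(8A^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $h\in L^2$, put $f=wh$ and $g=\Psi f$. Denote their Fourier coefficients by $f_n$ and $g_n$, and let $\xi=|f_0|$ and $\eta=|g_0|$. Since $\|f\|=\|g\|$,
\begin{equation}\label{eq:balance}
\|h\|^2-\|wg\|^2=D_f+D_g-(1-A^{-2})\xi^2-(A^2-1)\eta^2,
\end{equation}
where
\[
D_f=\sum_{n\ne0}(w_n^{-2}-1)|f_n|^2,\qquad D_g=\sum_{n\ne0}(1-w_n^2)|g_n|^2 .
\]
We must show that \eqref{eq:balance} is nonnegative. We have $f_0=\sum_n\overline{c_n}g_n$ and $g_0=\sum_nc_{-n}f_n$. Separate the terms $n=0$ and apply the Cauchy--Schwarz inequality to the others. Since $\sum_{n\ne0}|c_n|^2/(1-w_n^2)=1-j^2+S$, this gives
\begin{equation}\label{eq:CS}
(\xi-j\eta)^2\le(1-j^2+S)D_g,\qquad(\eta-j\xi)^2\le SD_f .
\end{equation}

In case (a) we may assume $j<1$, since otherwise $A=1$. Here $S\le1-j^2$, so
\[
D_f+D_g\ge\frac{(\xi-j\eta)^2+(\eta-j\xi)^2}{2(1-j^2)}\ge\frac{(1-j)^2(\xi^2+\eta^2)}{2(1-j^2)}\ge\frac{1-j}4(\xi^2+\eta^2).
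\]
This suffices, because $1-A^{-2}\le A^2-1\le(1-j)/4$.

In case (b) put $\delta=1/(8A^2)\le1/8$. By \eqref{eq:CS},
\[
D_g\ge(1-\delta)(\xi-j\eta)^2\ge(1-\delta)\xi^2-\tfrac14\xi\eta,\qquad
D_f\ge2A^2(\eta-j\xi)^2\ge2A^2\eta^2-\tfrac12\xi\eta .
\]
So \eqref{eq:balance} is at least $\frac78A^{-2}\xi^2+A^2\eta^2-\frac34\xi\eta\ge0$.
\end{proof}

\section{The drift and the kick}\label{sec:steps}

The estimate for the drift holds at every coupling. Case (a) of Lemma~\ref{lem:unitary} treats the low frequencies and case (b) the high ones.

\begin{prop}\label{prop:drift}
The operator $\mathcal D=\Gamma WU_{\rm d}W\Gamma^{-1}$ satisfies $\|\mathcal Df\|\le\|f\|$ for every local $f$.
\end{prop}

\begin{proof}
All factors preserve $m$, so we fix $m$. If $m=0$, then $U_{\rm d}$ acts as the identity and $W\le1$, and there is nothing to prove. Let $m\ne0$, and let $x$ be the last site of its support.

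\textbf{Reduction to Lemma~\ref{lem:unitary}.} By \eqref{eq:drift} and Lemma~\ref{lem:order}, $U_{\rm d}$ acts as multiplication by a function $\Psi$ of modulus one that depends only on the $p_y$ with $y\preceq x^+$. Hence the frequencies $l_y$ with $y\succ x^+$ are preserved, and we fix them too. If one of them is nonzero, they determine the edge, which is a momentum edge. Then $\Gamma$ and $W\le1$ are scalars, and the bound follows. We may therefore assume that they all vanish.

Let $Y=\{y:x\prec y\preceq x^+\}$, and let $n$ be the restriction of $l$ to $Y$. If $n=0$, the mode has the position edge $x$, and we put $w_0^2=A^2=1+\gamma_x(m_x)$. If $n\ne0$, it has a momentum edge at the last site $y$ of the support of $n$, and we put $w_n^{-2}=\alpha_y(n_y)\ge2$. For $y\in Y$ we have $|y|-|x|\in\{0,1\}$. Hence
\[
B^{-|x|}\Gamma W\le w,\qquad B^{|x|}W\Gamma^{-1}\le w,
\]
and it suffices to prove $\|w\Psi w\|\le1$. The multiplier $w$ acts only on the variables $p_y$ with $y\in Y$. We may thus freeze the variables $p_y$ with $y\preceq x$ and work on $\mathbb T^Y$.

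\textbf{The coefficients.} Every nontrivial factor of the product in \eqref{eq:drift} involves a frozen variable. So $\Psi$ is a product over $y\in Y$ of functions of $p_y$ of modulus one. By Lemma~\ref{lem:order}, the factor at $x^+$ is $\exp(i\kappa m_x\sin2\pi(p_x-p_{x^+}))$. With $a=\kappa|m_x|$ it follows that
\[
\sum_{n:\ n_{x^+}=\nu}|c_n|^2=J_\nu(a)^2\qquad(\nu\in\mathbb Z).
\]
In particular $j\le|J_0(a)|$. If $n_{x^+}=\nu\ne0$, then $w_n^{-2}-1=\min\{|\nu|,\Lambda^{|x|+1}\}^{1/2}$. For every other $n\ne0$ we have $w_n^{-2}-1\ge1$. Put $r=\min\{a,\Lambda^{|x|+1}\}^{1/2}$. Lemma~\ref{lem:bessel} gives $j\le C_{\rm Bes}/r$ and
\[
S\le J_0(a)^2+\sum_{\nu\ne0}\frac{J_\nu(a)^2}{|\nu|^{1/2}}+\Lambda^{-(|x|+1)/2}\le\frac{3C_{\rm Bes}}r .
\]

\textbf{Conclusion.} We have $A^2=1+c_{\rm wt}\min(a^2,r)$. Put $r_0=48C_{\rm Bes}$, so that $c_{\rm wt}r_0=c_{\rm Bes}/4$. If $r\ge r_0$, then $A^2\le2r/r_0$, so $3C_{\rm Bes}/r\le1/(8A^2)$ and case (b) applies. If $r<r_0$, then Lemma~\ref{lem:bessel}(i) gives
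\[
A^2-1\le c_{\rm wt}r_0\min(a^2,1)\le\frac{1-|J_0(a)|}4\le\frac{1-j}4,
\]
and case (a) applies.
\end{proof}

The size of $\Lambda=k\epsilon^2$ enters through the following bound.

\begin{lemma}\label{lem:spread}
For every site $x$, every integer $l\ne0$ and $s\in\{0,1,-1\}$,
\[
|J_s(Kl)|+\sum_{m\ne0}\frac{J_{m-s}(Kl)^2}{\gamma_x(m)}\le\frac C{\Lambda^{1/2}\alpha_x(l)} .
\]
\end{lemma}

\begin{proof}
Put $a=K|l|$. Bound the reciprocal of the minimum in $\gamma_x$ by the sum of the three reciprocals. By Lemma~\ref{lem:bessel}, the left side is at most
\[
C\bigl(a^{-1/2}+(\kappa^2a)^{-1}+(\kappa a)^{-1/2}+\Lambda^{-(|x|+1)/2}\bigr).
\]
Since $\epsilon\le1$, each of $a$, $\kappa a$ and $\kappa^2a$ is at least $\Lambda|l|\ge1$. So this expression is at most $C\Lambda^{-1/2}\min\{|l|,\Lambda^{|x|}\}^{-1/2}$. It remains to note that $\alpha_x(l)\le2\min\{|l|,\Lambda^{|x|}\}^{1/2}$.
\end{proof}

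\begin{prop}\label{prop:kick}
There is an absolute constant $C_{\rm mix}\ge1$ such that, if $\Lambda\ge C_{\rm mix}B^4$, the operator $\mathcal K=\widetilde W^{-1}U_{\rm k}\widetilde W^{-1}$ satisfies $\|\mathcal Kf\|\le\|f\|$ for every local $f$. Moreover $U_{\rm k}$ commutes with $\Gamma$.
\end{prop}

\begin{proof}
By \eqref{eq:kick}, the kick preserves $l$, and it changes $m_x$ only where $l_x\ne0$. So it preserves the location of the edge, and hence commutes with $\Gamma$. It suffices to bound $\mathcal K$ on the span of the modes with a given edge $x$ and a given frequency $l_x$. If $l_x=0$, all these modes have a position edge, so $\widetilde W^{-1}\le1$ on them.

Let $l_x\ne0$. The span is the tensor product of the $L^2$ space of the sites $\prec x$ with the $L^2$ space of the variable $q_x$. The kick acts by a unitary operator on the first factor and by multiplication by $\Psi=\exp(iKl_x\sin2\pi q_x)$ on the second. The weight $w=\widetilde W^{-1}$ acts on the second factor only, with
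\[
A^2=4B^2\alpha_x(l_x),\qquad w_m^{-2}-1=\tfrac12\gamma_x(m)\quad(m\ne0).
\]
Lemma~\ref{lem:spread} gives $8A^2\max(j,S)\le CB^2\Lambda^{-1/2}$. This is at most one if $C_{\rm mix}$ is large, and Lemma~\ref{lem:unitary}(b) applies.
\end{proof}

\section{The contraction and the proof of the main results}\label{sec:main}

Put $\theta=\exp(-c_{\rm mix}\epsilon^2)$.

\begin{prop}\label{prop:contraction}
If $\Lambda\ge C_{\rm mix}B^4$, then for every local $f$ of mean zero and every $t\ge0$,
\[
\|\Gamma W^{-1}U^tf\|\le\theta^t\,\|\Gamma W^{-1}f\| .
\]
\end{prop}

\begin{proof}
Since $\Gamma$ commutes with $U_{\rm k}$,
\begin{equation}\label{eq:factor}
\Gamma W^{-1}UW\Gamma^{-1}=(W^{-1}U_{\rm k}W^{-1})(\Gamma WU_{\rm d}W\Gamma^{-1})=G\,\mathcal K\,G\,\mathcal D .
\end{equation}
Each factor preserves the local functions of mean zero. Propositions~\ref{prop:drift} and~\ref{prop:kick}, together with \eqref{eq:gap}, bound the norm of the product by $1-c_{\rm mix}\epsilon^2\le\theta$.
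\end{proof}

For $B=1$, let $\mathcal H_-$ and $\mathcal H_+$ be the completions of the local functions in the norms $\|W^{-1}f\|$ and $\|Wf\|$. In both spaces, $\Pi f=\int f\,d\mu$ is the orthogonal projection onto the constants. The operators $W^{-1}UW$ and $WU^{-1}W^{-1}$ are adjoint on local functions. So for $\Lambda\ge C_{\rm mix}$, Proposition~\ref{prop:contraction} gives
\begin{equation}\label{eq:spectral}
\|U^t-\Pi\|_{\mathcal H_-\to\mathcal H_-}\le\theta^t,\qquad\|U^{-t}-\Pi\|_{\mathcal H_+\to\mathcal H_+}\le\theta^t .
\end{equation}

\begin{lemma}\label{lem:multiplication}
Multiplication by a bounded function $\phi\in L^2_R$ has norm at most $M_R\|\phi\|_\infty$ on $\mathcal H_-$ and on $\mathcal H_+$.
\end{lemma}

\begin{proof}
Decompose a local function into its part in $L^2_R$ and its parts with a given edge $x$, $|x|>R$, and given $(m_x,l_x)$. These subspaces are orthogonal in both norms, and multiplication by $\phi$ preserves each of them. On the first we use \eqref{eq:MR}. On each of the others $W$ is a scalar.
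\end{proof}

\begin{thm}\label{thm:main}
Let $d\ge1$, $0<\epsilon\le1$ and $k\epsilon^2\ge C_{\rm mix}$. Then \eqref{eq:mixing} holds for all $\phi,\psi\in L^2_R$ and $t\ge0$, and $(X,\mu,F_{k,\epsilon})$ is a K-automorphism. In particular it is ergodic and mixing of all orders.
\end{thm}

\begin{proof}
Take $B=1$. Subtracting the means of $\phi$ and $\psi$ does not increase their norms. Then Proposition~\ref{prop:contraction} and \eqref{eq:MR} give
\[
|\langle U^t\phi,\overline\psi\rangle|\le\|W^{-1}U^t\phi\|\,\|W\overline\psi\|\le M_R\,\theta^t\|\phi\|\|\psi\|,
\]
which is \eqref{eq:mixing}.

By the theorem of Rokhlin and Sinai \cite{RokhlinSinai}, an automorphism of a Lebesgue space is a K-automorphism if $h(F,\mathcal Q)>0$ for every finite partition $\mathcal Q$ with $H(\mathcal Q)>0$. We verify this condition.

First let $\mathcal P$ be a finite partition whose atoms depend only on the sites with $|x|\le R$. For $E\in\mathcal P$ put $T_Ef=U^t(\mathbf 1_EU^tf)$. By \eqref{eq:spectral} and Lemma~\ref{lem:multiplication}, the norm of $T_E$ on $\mathcal H_-$ is at most $\mu(E)+\delta_t$, where $\delta_t=3M_R\theta^t$. For atoms $E_0,\dots,E_{n-1}$ we obtain
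\[
\mu\Bigl(\bigcap_{i<n}F^{-2ti}E_i\Bigr)=\int T_{E_0}\cdots T_{E_{n-1}}1\,d\mu\le\prod_{i<n}\bigl(\mu(E_i)+\delta_t\bigr).
\]
Taking logarithms and averaging gives
\[
h(F^{2t},\mathcal P)\ge-\sum_{E\in\mathcal P}\mu(E)\log\bigl(\mu(E)+\delta_t\bigr).
\]
Hence $h(F^{2t},\mathcal P)\to H(\mathcal P)$ as $t\to\infty$.

Now let $H(\mathcal Q)>0$. Local sets generate the $\sigma$-algebra, so there is a partition $\mathcal P$ as above with $H(\mathcal Q|\mathcal P)<H(\mathcal Q)$. We have
\[
2t\,h(F,\mathcal Q)\ge h(F^{2t},\mathcal Q)\ge h(F^{2t},\mathcal P)-H(\mathcal P|\mathcal Q).
\]
The right side tends to $H(\mathcal P)-H(\mathcal P|\mathcal Q)=H(\mathcal Q)-H(\mathcal Q|\mathcal P)>0$. Thus $h(F,\mathcal Q)>0$.
\end{proof}

Mixing concerns initial states that are absolutely continuous with respect to $\mu$. A state that is out of equilibrium at every site is singular, and the norm of its density on $[-R,R]$ grows exponentially with $R$. The weight $\Gamma$ absorbs this growth.

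\begin{thm}\label{thm:equilibrium}
Let $d=1$, and let $\rho$ be a probability density in the Sobolev space $H^{1/4}(\mathbb T^2)$. Let $\mu_\rho$ be the product measure on $X$ with density $\rho$ at every site. If $0<\epsilon\le1$ and $k\epsilon^2\ge16\,C_{\rm mix}\|\rho\|^8$, then for every local $\phi$
\[
\int\phi\circ F^t\,d\mu_\rho=\int\phi\,d\mu+O\bigl(\exp(-c_{\rm mix}\epsilon^2t)\bigr)\qquad(t\to\infty).
\]
In particular $F^t_*\mu_\rho\to\mu$ weakly.
\end{thm}

\begin{proof}
Take $B=2\|\rho\|^2$, so that $\Lambda\ge C_{\rm mix}B^4$. Write $\rho_x=\rho(q_x,p_x)$ and $r_x=(\rho_x-1)\prod_{y\prec x}\rho_y$. All modes of $r_x$ have the edge $x$, and on them $W^2\le1+|\kappa m_x|^{1/2}$. At most $2|x|$ sites precede $x$, and $\|\rho\|\ge1$. Therefore
\[
\|\Gamma^{-1}Wr_x\|\le CB^{-|x|}\|\rho\|^{2|x|}\|\rho\|_{H^{1/4}}=C\,2^{-|x|}\|\rho\|_{H^{1/4}} .
\]
The density of $\mu_\rho$ on $[-R,R]$ is $1+\sum_{|x|\le R}r_x$. So every $f\in L^2_R$ of mean zero satisfies
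\[
\Bigl|\int f\,d\mu_\rho\Bigr|\le\sum_{|x|\le R}|\langle f,r_x\rangle|\le C\|\rho\|_{H^{1/4}}\|\Gamma W^{-1}f\|,
\]
uniformly in $R$. Apply this to $f=U^t(\phi-\Pi\phi)$ and use Proposition~\ref{prop:contraction}.
\end{proof}

For a finite set of sites, the \textbf{finite system} is defined by \eqref{eq:model} with the sum restricted to neighbours in the set. It need not be ergodic, but when it is large the time averages of local observables are close to their space averages.

\begin{corollary}\label{cor:averages}
Assume \eqref{eq:range}. Let $\phi\in L^2_R$ and $L>R$, and let $\phi^*_L$ be the infinite-time Birkhoff average of $\phi$ for the finite system on $\{|x|\le L\}$. Then
\[
\Bigl\|\phi^*_L-\int\phi\,d\mu\Bigr\|^2\le\frac{CM_R\|\phi\|^2}{\epsilon^2(L-R)} .
\]
\end{corollary}

\begin{proof}
We may assume that $\phi$ has mean zero. Put $n=L-R$. For $t\le n$, the finite system evolves $\phi$ into the same function $U^t\phi$ as the infinite one. So $\phi_L^*$ is an orthogonal projection of $n^{-1}\sum_{t<n}U^t\phi$. By \eqref{eq:mixing}, this average has squared norm at most $2M_R\|\phi\|^2/(n(1-\theta))$.
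\end{proof}

\section{Diffusion of the momenta}\label{sec:diffusion}

The first equation of \eqref{eq:model} defines a real lift of each momentum, with
\[
p_x(t)-p_x(0)=k\sum_{s<t}\sin2\pi q_x(s).
\]

\begin{thm}\label{thm:diffusion}
Assume \eqref{eq:range}, and let the initial point have the law $\mu$. For each site $x$, the variance of $p_x(t)-p_x(0)$, divided by $t$, converges to a number $\sigma^2$ with
\[
\Bigl|\frac{\sigma^2}{k^2}-\frac12\Bigr|\le\frac C{(k\epsilon^2)^{1/2}} .
\]
The process $p_x(t)-p_x(0)$ can be realized on one probability space with a standard Brownian motion $\mathsf B$ so that, almost surely, it equals $\sigma\mathsf B(t)+o(t^{1/3})$.
\end{thm}

We increase $C_{\rm mix}$, if necessary, so that this bound gives $\sigma^2\ge k^2/4$. The central limit theorem and the law of the iterated logarithm then hold with nonzero variance.

\begin{proof}
By translation invariance we may take $x=0$. Let $B=1$, $\phi=\sin2\pi q_0$ and $\chi_t=\langle U^t\phi,\phi\rangle$. By \eqref{eq:mixing}, the limit exists and equals $\sigma^2=k^2(\frac12+2\sum_{t\ge1}\chi_t)$.

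\textbf{The invariance principle.} We use the following criterion of Gou\"ezel \cite[Theorem 2.1 and Proposition 2.3]{Gouezel}. Let $(Z_t)$ be a bounded centred stationary process. Suppose that for small real $\tau_0,\dots,\tau_{n-1}$,
\[
\mathbb E\exp\Bigl(i\sum_{t<n}\tau_tZ_t\Bigr)=\ell(\mathcal L_{\tau_{n-1}}\cdots\mathcal L_{\tau_0}u),
\]
where the $\mathcal L_\tau$ are bounded operators on a Banach space, $u$ is a vector and $\ell$ is a continuous functional. Suppose also that $\tau\mapsto\mathcal L_\tau$ is norm continuous at zero, and that $\mathcal L_0^n$ converges exponentially to a projection of rank one. Then the almost sure invariance principle holds with every error exponent greater than $1/4$.

We apply this on $\mathcal H_+$, with $Z_t=k\phi\circ F^t$, $\mathcal L_\tau f=U^{-1}(\exp(i\tau k\phi)f)$, $u=1$ and $\ell=\Pi$. The hypotheses follow from \eqref{eq:spectral} and Lemma~\ref{lem:multiplication}. It remains to show that $|\sum_{t\ge1}\chi_t|\le C\Lambda^{-1/2}$.

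\textbf{The first two correlations.} Since $U_{\rm k}\phi=\phi$, we have $\chi_t=\langle U_{\rm d}U^{t-1}\phi,\phi\rangle$. The function $\phi$ is a combination of the two modes $\exp(2\pi isq_0)$, $s=\pm1$. By \eqref{eq:drift},
\begin{equation}\label{eq:firststep}
U_{\rm d}^{\pm1}\exp(2\pi isq_0)=\exp(2\pi isq_0)\sum_{l\ne0}b_l\exp(2\pi i\,l\cdot p),\qquad\sum_l|b_l|^2=1 .
\end{equation}
The term $l=0$ is absent because the coupling involves only differences of momenta, so that $\sum_yl_y=\pm s$. Hence $\chi_1=0$. Next, $\chi_2=\langle U_{\rm k}U_{\rm d}\phi,U_{\rm d}^{-1}\phi\rangle$. The kick preserves $l$, and each matrix element that occurs here contains a factor $J_n(Kl_y)$ with $l_y\ne0$ and $|n|\le2$. Lemma~\ref{lem:bessel}(ii) gives $|\chi_2|\le CK^{-1/2}\le C\Lambda^{-1/2}$.

\textbf{The remaining sum.} We work in the space of $L^2$ functions of mean zero, to which $\mathcal D$ and $\mathcal K$ extend as contractions. Put $u_\pm=W^{-1}U_{\rm k}^{\pm1}U_{\rm d}^{\pm1}\phi$. By \eqref{eq:factor},
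\[
\chi_t=\langle\mathcal D(G\mathcal KG\mathcal D)^{t-3}u_+,u_-\rangle\qquad(t\ge3).
\]
Let $h=\sum_{n\ge0}(G\mathcal KG\mathcal D)^nu_+$ and $g=\mathcal Dh$. Then $\sum_{t\ge3}\chi_t=\langle g,u_-\rangle$ and $h=u_++G\mathcal KGg$. Put $Q=(1-G^2)^{1/2}$. Since $Q^2+G^2=1$, the Cauchy--Schwarz inequality in each Fourier coefficient gives
\[
\|g\|^2\le\|h\|^2\le\|Q^{-1}u_+\|^2+\|\mathcal KGg\|^2\le\|Q^{-1}u_+\|^2+\|Gg\|^2 .
\]
Thus $\|Qg\|\le\|Q^{-1}u_+\|$, and
\begin{equation}\label{eq:tail}
\Bigl|\sum_{t\ge3}\chi_t\Bigr|\le\|Q^{-1}u_+\|\,\|Q^{-1}u_-\| .
\end{equation}

The weight $Q^{-2}W^{-2}$ equals $2/\gamma_y(m_y)$ at a position edge $y$ and $\frac43\alpha_y(l_y)$ at a momentum edge $y$. Apply $U_{\rm k}^{\pm1}$ to one mode of \eqref{eq:firststep}, and let $y$ be the last site of the support of $l$. The resulting modes have the edge $y$. Those with $m_y=m$ carry the squared mass $J_{m-s'}(Kl_y)^2$, where $s'=s$ if $y=0$ and $s'=0$ otherwise. By Lemma~\ref{lem:spread}, their total weighted squared mass is
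\[
\frac43\alpha_y(l_y)J_{s'}(Kl_y)^2+\sum_{m\ne0}\frac{2J_{m-s'}(Kl_y)^2}{\gamma_y(m)}\le C\Lambda^{-1/2}.
\]
Different $l$ give orthogonal contributions. Hence $\|Q^{-1}u_\pm\|^2\le C\Lambda^{-1/2}$, and \eqref{eq:tail} completes the proof.
\end{proof}

\section{Invariant tori in every finite chain}\label{sec:finite}

This section shows that the accelerator islands of the standard map survive the coupling in chains of every length. For an integer $n\ge1$ define the window
\[
\Omega_n=\Bigl\{(k,\epsilon):\ n<k<\sqrt{n^2+(2\pi)^{-2}},\ \ 0<\epsilon<\frac1{8\pi}\Bigr\}.
\]
For large $n$, its nonempty open part $\epsilon>(C_{\rm mix}/n)^{1/2}$ lies in the range \eqref{eq:range}.

\begin{thm}\label{thm:finite}
For almost every $(k,\epsilon)\in\Omega_n$ and every $N\ge1$, the finite system on $\{1,\dots,N\}\subset\mathbb Z$ is not ergodic. It has invariant tori filling a set of positive measure, on which $p_x(t)=nt+O(1)$ at every site.
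\end{thm}

\begin{proof}
We use the KAM theorem in the following form \cite[Appendix 8]{Arnold}, \cite{Douady}. Suppose that an elliptic fixed point of an analytic symplectic map has no resonance of order at most four, and that the twist matrix of its Birkhoff normal form is invertible. Then every neighbourhood of the point contains a set of invariant tori of positive measure. Since there are countably many $N$, we may fix $N$.

\textbf{The fixed point.} Parametrize $\Omega_n$ by $a=(K^2-4\pi^2n^2)^{1/2}\in(0,1)$ and $\kappa\in(0,1/4)$. We also allow $\kappa=0$. Choose $q_*$ with $k\sin2\pi q_*=n$ and $K\cos2\pi q_*=-a$. The configuration $q_x=q_*$, $p_x=0$ is fixed on the torus, and its lifted momenta increase by $n$ at each step. It suffices to verify the KAM hypotheses at this point for almost every $(a,\kappa)$.

The Laplacian of the path has the eigenvalues $2-2\cos(\pi j/N)$, $0\le j<N$. Its orthonormal eigenvectors are
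\[
\varphi_0(x)=N^{-1/2},\qquad\varphi_j(x)=(2/N)^{1/2}\cos\bigl(\pi j(x-\tfrac12)/N\bigr)\quad(j\ge1).
\]
In the $j$th component the linearized map is $(u,v)\mapsto(u+s_j(v-au),\,v-au)$, where $s_j=1+\kappa(2-2\cos(\pi j/N))\in[1,2)$. It is elliptic, with frequency $\omega_j\in(0,\pi/2)$ given by $2\cos\omega_j=2-as_j$.

\textbf{Resonances.} We have $2-2\cos2\omega_0=a(4-a)>as_j$, so $\omega_0\le\omega_j<2\omega_0$. Therefore no sum of three frequencies with arbitrary signs lies in $2\pi\mathbb Z$. This includes the case $\kappa=0$.

For $\kappa>0$ the $s_j$ are distinct. The functions $\partial_a\omega_j=(a(4/s_j-a))^{-1/2}$ are then linearly independent in $a$, because they have distinct singularities $4/s_j$. So every nontrivial integer combination of the $\omega_j$ is a nonconstant analytic function of $a$. Resonances of any order therefore occur only on a null set of parameters.

\textbf{Reduction of the twist condition to $\kappa=0$.} In each component choose a complex canonical coordinate $\zeta_j$ in which the linear map is multiplication by $\exp(i\omega_j)$, using the same analytic formula in $(a,s_j)$ for all $j$. By the absence of resonances among three frequencies, the time-one map of a unique cubic Hamiltonian removes the quadratic terms of the map. This change of variables is analytic in $(a,\kappa)$, including at $\kappa=0$.

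After this change, write the coefficient of $\zeta_j|\zeta_{j'}|^2$ in the $j$th component as $i\exp(i\omega_j)\tau_{jj'}$. At non-resonant parameters, the next step of the normalization removes the other cubic terms and leaves these unchanged. So $\tau$ is the twist matrix. Its determinant is analytic in $(a,\kappa)$, and it suffices to show that it is nonzero at $\kappa=0$.

At $\kappa=0$, the coordinates $z_x=\sum_j\varphi_j(x)\zeta_j$ are those of the separate standard maps. By uniqueness, the cubic Hamiltonian is the sum of those for the separate maps. The monomials $\zeta_j|\zeta_{j'}|^2$ can come only from the terms $z_x|z_x|^2$. If $\tau_*$ is the twist of one standard map, it follows that
\[
\tau_{jj'}=\frac{\tau_*}NT_{jj'},\qquad T_{jj'}=N(2-\delta_{jj'})\sum_x\varphi_j(x)^2\varphi_{j'}(x)^2 .
\]

\textbf{The twist of one map.} The deviation $u_t=q(t)-q_*$ satisfies
\[
u_{t+1}-2u_t+u_{t-1}=-au_t+bu_t^2+b'u_t^3+O(u_t^4),\qquad b=-2\pi^2n,\quad b'=\tfrac23\pi^2a .
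\]
Substitute the formal expansion $u_t=r\cos\omega t+r^2(\beta_0+\beta_2\cos2\omega t)+\cdots$. The terms of order $r^2$ give $\beta_0=b/(2a)$ and $\beta_2=b/(2a(a-3))$. The first harmonic then gives
\[
a-(2-2\cos\omega)=r^2\Bigl(\frac{b^2(5-2a)}{2a(3-a)}+\frac34b'\Bigr)+O(r^4).
\]
The bracket is positive for $0<a<1$. The frequency thus changes at order $r^2$, which means that $\tau_*\ne0$.

\textbf{The matrix $T$.} The sum $N\sum_x\varphi_j^2\varphi_{j'}^2$ equals $1$ if $j=0$ or $j'=0$. By the orthogonality of cosines, it equals $1+\frac12\delta_{jj'}-\frac12\delta_{j+j',N}$ otherwise. Hence $T=2\mathbf 1\mathbf 1^\top+E$, where $\mathbf 1$ is the vector of ones and $E$ is block diagonal. The index $0$, and the index $N/2$ if $N$ is even, each give a block $(-1)$. Every other pair $\{j,N-j\}$ gives the block
\[
\begin{pmatrix}-1/2&-1\\-1&-1/2\end{pmatrix},
\]
whose eigenvalues are $-3/2$ on $(1,1)$ and $1/2$ on $(1,-1)$. So $E$ is invertible, and $\mathbf 1^\top E^{-1}\mathbf 1\le-1$. Therefore
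\[
\det T=(1+2\,\mathbf 1^\top E^{-1}\mathbf 1)\det E\ne0 .
\]

The KAM theorem now applies for almost every $(a,\kappa)$. The tori in a small neighbourhood of the fixed point form an invariant set whose measure lies strictly between zero and one. On them $p_x(t)-nt$ is bounded.
\end{proof}

\appendix

\section{Notation and constants}\label{sec:constants}

The symbols $K$, $\kappa$, $\Lambda$ and $L^2_R$ are fixed in Convention~\ref{conv:parameters}. The order $\prec$ and the site $x^+$ are those of Definition~\ref{def:order}, and $\gamma_x$, $\alpha_x$, $W$, $\widetilde W$, $\Gamma$ and $G$ are those of Definition~\ref{def:weights}. The bound $M_R$ is defined in \eqref{eq:MR}. The constants are chosen in the following order, and none depends on $d$, $k$, $\epsilon$ or $B$.
\begin{description}
\item[$c_{\rm Bes}$, $C_{\rm Bes}$] bounds for the Bessel coefficients (Lemma~\ref{lem:bessel}).
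\item[$c_{\rm wt}=c_{\rm Bes}/(192C_{\rm Bes})$] size of the weight at a position edge.
\item[$c_{\rm mix}=c_{\rm wt}/4$] rate of mixing, in units of $\epsilon^2$.
\item[$C_{\rm mix}$] threshold for $k\epsilon^2$ (Proposition~\ref{prop:kick}), enlarged after Theorem~\ref{thm:diffusion}.
\end{description}

\begin{thebibliography}{99}

\bibitem{AltmannKantz} E. G. Altmann and H. Kantz, Hypothesis of strong chaos and anomalous diffusion in coupled symplectic maps, \emph{Europhys. Lett.} 78 (2007), 10008.

\bibitem{Arnold} V. I. Arnold, \emph{Mathematical Methods of Classical Mechanics}, 2nd ed., Springer, 1989.

\bibitem{BaladiTsujii} V. Baladi and M. Tsujii, Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms, \emph{Ann. Inst. Fourier} 57 (2007), 127--154.

\bibitem{BergerCarrasco} P. Berger and P. D. Carrasco, Non-uniformly hyperbolic diffeomorphisms derived from the standard map, \emph{Comm. Math. Phys.} 329 (2014), 239--262.

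\bibitem{BKP} B. Bertini, P. Kos and T. Prosen, Exact correlation functions for dual-unitary lattice models in $1+1$ dimensions, \emph{Phys. Rev. Lett.} 123 (2019), 210601.

\bibitem{BKL} M. Blank, G. Keller and C. Liverani, Ruelle--Perron--Frobenius spectrum for Anosov maps, \emph{Nonlinearity} 15 (2002), 1905--1973.

\bibitem{BXY} A. Blumenthal, J. Xue and L.-S. Young, Lyapunov exponents for random perturbations of some area-preserving maps including the standard map, \emph{Ann. of Math.} 185 (2017), 285--310.

\bibitem{BricmontKupiainen} J. Bricmont and A. Kupiainen, High temperature expansions and dynamical systems, \emph{Comm. Math. Phys.} 178 (1996), 703--732.

\bibitem{BunimovichSinai} L. A. Bunimovich and Ya. G. Sinai, Spacetime chaos in coupled map lattices, \emph{Nonlinearity} 1 (1988), 491--516.

\bibitem{Chirikov} B. V. Chirikov, A universal instability of many-dimensional oscillator systems, \emph{Phys. Rep.} 52 (1979), 263--379.

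\bibitem{CDKP} A. Christopoulos, A. De Luca, D. L. Kovrizhin and T. Prosen, Dual symplectic classical circuits: an exactly solvable model of many-body chaos, arXiv:2307.01786.

\bibitem{Douady} R. Douady, Stabilit\'e ou instabilit\'e des points fixes elliptiques, \emph{Ann. Sci. \'Ecole Norm. Sup.} 21 (1988), 1--46.

\bibitem{Duarte} P. Duarte, Plenty of elliptic islands for the standard family of area preserving maps, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 11 (1994), 359--409.

\bibitem{FMV} M. Falcioni, U. Marini Bettolo Marconi and A. Vulpiani, Ergodic properties of high-dimensional symplectic maps, \emph{Phys. Rev. A} 44 (1991), 2263--2270.

\bibitem{FRS} F. Faure, N. Roy and J. Sj\"ostrand, Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances, \emph{Open Math. J.} 1 (2008), 35--81.

\bibitem{Gouezel} S. Gou\"ezel, Almost sure invariance principle for dynamical systems by spectral methods, \emph{Ann. Probab.} 38 (2010), 1639--1671.

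\bibitem{KanekoKonishi} K. Kaneko and T. Konishi, Diffusion in Hamiltonian dynamical systems with many degrees of freedom, \emph{Phys. Rev. A} 40 (1989), 6130--6133.

\bibitem{Kapustin} A. Kapustin, On thermalization in many-body classical Floquet systems, arXiv:2603.13631.

\bibitem{Lakshminarayan} A. Lakshminarayan, Solvable models of many-body chaos from dual-Koopman circuits, arXiv:2307.04950.

\bibitem{LiuShi} Z. Liu and Y. Shi, Quantitative exponential mixing for the randomized Chirikov standard map, arXiv:2605.20702.

\bibitem{NVH} A. Nahum, S. Vijay and J. Haah, Operator spreading in random unitary circuits, \emph{Phys. Rev. X} 8 (2018), 021014.

\bibitem{OpenAI} OpenAI, Positive metric entropy for the standard map at large parameters, preprint, 2026, github.com/openai/math.

\bibitem{PesinSinai} Ya. B. Pesin and Ya. G. Sinai, Space-time chaos in chains of weakly interacting hyperbolic mappings, \emph{Adv. Soviet Math.} 3 (1991), 165--198.

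\bibitem{RRW} A. B. Rechester, M. N. Rosenbluth and R. B. White, Fourier-space paths applied to the calculation of diffusion for the Chirikov--Taylor model, \emph{Phys. Rev. A} 23 (1981), 2664--2672.

\bibitem{RokhlinSinai} V. A. Rokhlin and Ya. G. Sinai, Construction and properties of invariant measurable partitions, \emph{Dokl. Akad. Nauk SSSR} 141 (1961), 1038--1041.

\bibitem{Slijepcevic} S. Slijep\v cevi\'c, Positivity of metric entropy of the standard map at large parameters, arXiv:2611.09361.

\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
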